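\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{notation}{Notation}
\newtheorem{observation}{Observation}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calM}{\mathcal M}
\newcommand{\calU}{\mathcal U}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\tH}{\widetilde{\operatorname{H}}}
\newcommand{\Sp}{\operatorname{Sp}}
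\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ct}{\mathrm{ct}}

\title{Torsion of every order in the cohomology of moduli of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for any fixed $g\ge 2$, every finite abelian group embeds in the integral cohomology of $\Mbar_{g,n}$ once $n$ is large, and that all orders up to a constant multiple of $n$ occur. The same holds for the coarse space and for its resolutions. The torsion is built from Saito--Kurokawa representations of prime level.
\end{abstract}
\maketitle

\section{Introduction}
The rational cohomology of the moduli spaces of stable curves has been studied in great detail. Far less is known with integer coefficients, and most of what is known comes from explicit presentations in low genus. For instance, Inchiostro \cite{Inc22} writes $\Mbar_{1,2}$ as a weighted blow-up, and deduces that it has no nonconstant Brauer classes and that its Chow ring is $\bZ[x,y]/(xy,24x^2+24y^2)$.

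Computations of this kind lead to a basic question: which torsion can occur in a given genus? In genus zero there is none \cite{Kee92}. In the example above, the torsion lies at the primes $2$ and $3$, which divide the orders of the automorphism groups. A stable pointed curve of genus $g\ge2$ has no automorphism of prime order $p>2g+1$, so one could hope that the cohomology of $\Mbar_{g,n}$ is torsion free away from the primes $p\le 2g+1$, or at least that the exponent of its torsion is bounded in terms of $g$. Our main result is that there is no restriction at all. We write $L_m:=\operatorname{lcm}(1,2,\dots,m)$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If $g\ge 2$, $m\ge2$ and $n\ge Cm$, then there is an odd integer $j\le Cm$ such that
$$\oH^j(\Mbar_{g,n},\bZ)\quad\text{contains a subgroup isomorphic to}\quad(\bZ/L_m)^{\oplus m^m}.$$
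The same holds, with a constant depending only on $g$, for the coarse moduli space $\overline M_{g,n}$ and for every smooth projective variety with a birational morphism to $\overline M_{g,n}$.
\end{theorem}

In particular, every finite abelian group embeds in the cohomology of $\Mbar_{2,n}$ for $n$ large. In each genus $g\ge2$ there is $p$-torsion for every prime $p\le n/C$, the exponent of the torsion grows at least exponentially with $n$, and for each $p$ the number of generators of the $p$-torsion grows faster than exponentially.

In genus two the torsion does not depend on the choice of a compactification. Let $\calM_{2,n}^{\ct}$ be the stack of curves of compact type, and let $\calX^n$ be the $n$-th fiber power of the universal principally polarized abelian surface.

\begin{theorem}\label{thm:compactifications}
There is an absolute constant $C$ such that, if $n\ge Cm$ and $\calY$ is a proper Deligne--Mumford stack containing $\calM_{2,n}^{\ct}$ or $\calX^n$ as an open substack, then $\oH^{\mathrm{odd}}(\calY,\bZ)$ has an element of order $L_m$.
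\end{theorem}

The idea of the proof is the following. On the moduli space of abelian surfaces with level $p$ structure there are classes of degree two which vanish near the boundary; they come from cuspidal Saito--Kurokawa representations (Section \ref{sec:level}). Modulo $p^k$, the level structure can be exchanged for a local system which is a direct summand of a tensor power of the standard one. We arrange for this local system to have no rational cohomology in degree two, and show that the resulting class has a Bockstein of large order (Section \ref{sec:coefficients}). Each tensor factor is then realized by a marked point. Since our class vanishes near the boundary, it extends to any compactification, and so does its Bockstein (Section \ref{sec:curves}).

\subsection{Background on torsion in moduli of curves}
Integral Chow rings of moduli of curves have been computed for small $g$ and $n$, see for example \cite{EG98,Lar21,DPV21,Inc22,Bis26}. On the side of cohomology, the torsion of $\oH^3$ is a quotient of the Brauer group. Bartling and Ito \cite{BI24} prove that the Brauer group of $\Mbar_{g,n}$ over $\overline\bQ$ vanishes for $g\ge4$, and in several cases of lower genus. When the genus is large with respect to the degree, Galatius \cite{Gal04} computes the mod $p$ homology of the moduli of smooth curves, and Ebert and Giansiracusa \cite{EbG11} detect many torsion classes on $\Mbar_{g,n}$. We are not aware of an earlier example of $p$-torsion in $\oH^*(\Mbar_{g,n},\bZ)$ with $p>2g+1$.

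Several ideas that we use are due to others. Petersen and Tommasi \cite{PT14} study $\Mbar_{2,n}$ through the cohomology of local systems on $\calA_2$ outside the middle degree, and Petersen \cite{Pet15} determines this cohomology rationally, including the contribution of the Saito--Kurokawa representations of level one. The exchange of level for weight modulo $p$ is a classical technique, see \cite{AS86}. The limits over finite covers in Subsection \ref{subsec:covers} are those of completed cohomology \cite{Eme06}, and the use of Steinberg modules in Subsection \ref{subsec:steinberg} is modelled on Haboush's work \cite{Hab75}.

\subsection{Conventions.}
We work over $\mathbb C$. Stacks are separated Deligne--Mumford stacks of finite type, and their cohomology is that of the associated analytic stack. The letter $p$ always denotes a prime. If $M$ is a local system of lattices, we denote by $\beta:\oH^i(-,M/p^k)\to\oH^{i+1}(-,M)$ the Bockstein map. We make no attempt to optimize constants.

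\section{Interior classes of level $p$}\label{sec:level}
The goal of this section is Proposition \ref{prop:input}, which provides the classes that we will later turn into torsion.

\begin{definition}
A cohomology class on a stack $\calU$, with coefficients in a local system, is \emph{interior} if it restricts to zero over the complement of a compact subset of the coarse space of $\calU$.
\end{definition}

\begin{observation}\label{obs:interior}
Classes coming from compactly supported cohomology are interior. Interior classes are preserved by change of coefficients, by cup product with an arbitrary class, by proper pull-back, and by transfer along a finite \'etale cover. If $\calU$ is open in a stack $\calY$, then an interior class with constant coefficients extends to $\calY$. Indeed, if it vanishes outside the compact set $K$, one uses the Mayer--Vietoris sequence of the cover $\calY=\calU\cup(\calY\smallsetminus K)$.
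\end{observation}

\begin{notation}
We will use the following notation:
\begin{enumerate}
\item $G:=\Sp_4$ over $\bZ$, and $V\cong V^\vee$ is its standard representation, with a basis $e_1,\dots,e_4$ of weights $(1,0),(0,1),(0,-1),(-1,0)$. The upper triangular Borel subgroup is $B$.
\item For $a\ge b\ge0$, we let $V_{a,b}$ be the irreducible representation of $G_\bQ$ of highest weight $(a,b)$. It is \emph{regular} if $a>b>0$.
\item $\Gamma:=G(\bZ)$, and $\Gamma(p)$ is the kernel of the surjection $\Gamma\to G(\bF_p)$.
\item $\calA$ and $\calA(p)$ are the quotient stacks of the Siegel upper half space by $\Gamma$ and $\Gamma(p)$. We identify their cohomology with that of $\Gamma$ and $\Gamma(p)$, and we denote by $\oH^i_!$ the image of $\oH^i_c\to\oH^i$.
\end{enumerate}
\end{notation}

\subsection{Saito--Kurokawa classes}
We use the following form of the lifting constructed by Piatetski-Shapiro \cite{PS83}. Here $\nu$ is the normalized absolute value.

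\begin{theorem}[{\cite[Theorem 3.1]{Sch05}}]\label{thm:SK}
Let $\pi$ be a cuspidal automorphic representation of $\operatorname{PGL}_2$ over $\bQ$. Let $S$ be a nonempty set of places at which $\pi$ is square integrable, such that $(-1)^{\#S}=\varepsilon(\frac12,\pi)$. Then there is a cuspidal automorphic representation $\Pi$ of $\operatorname{PGSp}_4$ over $\bQ$ such that:
\begin{enumerate}
\item for $v\notin S$, the component $\Pi_v$ is the Langlands quotient of the representation $\nu^{1/2}\pi_v\rtimes\nu^{-1/2}$ induced from the Siegel parabolic, and
\item if $v\in S$ is finite and $\pi_v$ is the Steinberg representation, then $\Pi_v$ is the constituent $\tau(T,\nu^{-1/2})$ of the unramified principal series $\nu\times1\rtimes\nu^{-1/2}$.
\end{enumerate}
\end{theorem}

If $\pi_\infty$ is the discrete series of weight $2a+4$, with $a\ge0$, then the Langlands quotient in (1) is a non-tempered cohomological representation. Its $(\mathfrak g,K_\infty^\circ)$-cohomology with coefficients in $V_{a,a}$ is nonzero in degrees $2$ and $4$ (see \cite[Section 4]{Sch05} and \cite[Section 4]{Pet15}).

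For $a\ge0$ even, let $s(p,a)$ be the number of newforms for $\Gamma_0(p)$ of weight $2a+4$ and root number $-1$. By \cite[Theorems 2.1 and 2.2]{Mar18} we have $s(p,a)=(2a+3)(p-1)/24+O(h_p)$ with an absolute implied constant, where $h_p=O(\sqrt p\log p)$ is the class number of $\bQ(\sqrt{-p})$. Therefore
\begin{equation}\label{eq:newforms}
\lim_{a\to\infty}s(p,a)=\infty\quad\text{for every }p,\qquad\text{and}\qquad\lim_{p\to\infty}s(p,0)=\infty.
\end{equation}

\begin{prop}\label{prop:SK}
For every even $a\ge0$ we have $\dim\oH^2_!(\calA(p),V_{a,a})^{B(\bF_p)}\ge s(p,a)$.
\end{prop}
\begin{proof}
Let $\pi$ be the representation attached to one of the newforms counted by $s(p,a)$. The weight is divisible by $4$, so the Atkin--Lehner eigenvalue equals the root number $-1$, and $\pi_p$ is the Steinberg representation. We apply Theorem \ref{thm:SK} with $S=\{p\}$. The resulting $\Pi$ is unramified at the primes $\ell\ne p$. Its component at $p$ has a nonzero Iwahori-fixed vector, as does every constituent of an unramified principal series \cite{Bor76}. The Satake parameters of $\Pi_\ell$ are those of $\pi_\ell$ together with $\ell^{\pm1/2}$, so different newforms give non-isomorphic representations.

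Consider the Shimura variety whose level is the Iwahori subgroup at $p$ and is hyperspecial at the other primes. It is connected, and its underlying space is the quotient of $\calA(p)$ by $B(\bF_p)$. Each $\Pi$ gives a nonzero summand of its cuspidal cohomology in degree $2$ with coefficients in $V_{a,a}\otimes\mathbb C$. We conclude since cuspidal cohomology injects into $\oH^2_!$ (see \cite[Corollary 5.5]{Bor81} and \cite[Section 3.4]{Pet15}).
\end{proof}

\subsection{Classes that vanish on a finite cover}\label{subsec:covers}
For a finite $\Gamma$-module $M$ we set
$$\tH(M):=\varinjlim_{\Gamma'}\oH^2(\Gamma',M),$$
where $\Gamma'$ runs over the normal subgroups of finite index of $\Gamma$. The group $\Gamma$ acts on $\tH(M)$, and the image of $\oH^2(\Gamma(p),M)$ is fixed by $\Gamma(p)$.

\begin{observation}\label{obs:limit}
The analogous limit in degree one is zero. Indeed, a class of degree one becomes a homomorphism to $M$ on a subgroup of finite index, and it vanishes on the kernel of this homomorphism. Moreover, suppose that $M$ is killed by $p^k$ and that $T$ is a $\Gamma$-module which is free of finite rank over $\bZ_{(p)}$. Then $\tH(M\otimes T)=\tH(M)\otimes T$ as $\Gamma$-modules, since a small enough $\Gamma'$ acts trivially on $T/p^k$.
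\end{observation}

\begin{lemma}\label{lemma:congruence}
Let $W=V^{\otimes w}$ for some $w\ge0$.
\begin{enumerate}
\item The order of the kernel of $\oH^2(\Gamma(p),W/p^k)\to\tH(W/p^k)$ is bounded independently of $k$.
\item If $p$ is odd, then $\oH^1(\Gamma(p),\bF_p)$ has dimension $10$, and the kernel of $\oH^2(\Gamma(p),\bF_p)\to\tH(\bF_p)$ has dimension at most $45$.
\item The inclusion $p^{k-1}:\bZ/p\to\bZ/p^k$ induces an injection $\tH(\bZ/p)\to\tH(\bZ/p^k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Point (3) follows from the long exact sequence in cohomology and Observation \ref{obs:limit}.

Let $M=W/p^k$, and let $\widehat\Gamma(p)$ be the profinite completion of $\Gamma(p)$. We take the limit of the Hochschild--Serre spectral sequences of the subgroups $\Gamma'\subseteq\Gamma(p)$. By Observation \ref{obs:limit} we obtain $\oH^1(\widehat\Gamma(p),M)=\oH^1(\Gamma(p),M)$ and an exact sequence
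$$\oH^2(\widehat\Gamma(p),M)\to\oH^2(\Gamma(p),M)\to\tH(M).$$
By the congruence subgroup property \cite{Men65,BMS67} we have $\widehat\Gamma(p)=K\times\prod_{\ell\ne p}G(\bZ_\ell)$, where $K$ is the kernel of $G(\bZ_p)\to G(\bF_p)$. For $\ell\ne p$ and $i=1,2$,
$$\oH^i(G(\bZ_\ell),\bF_p)=\oH^i(G(\bF_\ell),\bF_p)=0.$$
Indeed, for $\ell$ odd $G(\bF_\ell)$ is perfect with trivial Schur multiplier \cite{Ste81}, whereas the abelianization and the Schur multiplier of $G(\bF_2)\cong S_6$ have order $2$. The factors $G(\bZ_\ell)$ act trivially on $M$, so $\oH^i(\widehat\Gamma(p),M)=\oH^i(K,M)$ for $i\le2$.

We now use the results of Lazard \cite[Chapter V]{Laz65}. The continuous cohomology groups $\oH^i(K,W\otimes\bZ_p)$ are finitely generated over $\bZ_p$, and after inverting $p$ they embed in the cohomology of the Lie algebra $\mathfrak{sp}_4$. By Whitehead's lemma, $\oH^2(K,W\otimes\bZ_p)$ is finite. The order of $\oH^2(K,W/p^k)$ is at most the order of this group times the order of the torsion of $\oH^3(K,W\otimes\bZ_p)$, which proves (1). For $p$ odd $K$ is a uniform pro-$p$ group of dimension $10$, so $\oH^*(K,\bF_p)$ is an exterior algebra on $10$ generators of degree one. This proves (2).
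\end{proof}

\subsection{Interior classes modulo $p$}
Proposition \ref{prop:SK} and Lemma \ref{lemma:congruence} would be enough to produce torsion of every order. For the linear bound in Theorem \ref{thm:main} we also need interior classes that survive modulo $p$, and we find them by a dimension count.

Let $p\ge3$, so that $Y:=\calA(p)$ is a smooth variety. Let $\overline Y$ be its Igusa compactification, with boundary $D$. We recall the following facts (see \cite{Igu67,Yam76,HS02}).
\begin{enumerate}
\item $\overline Y$ is smooth and projective, $G(\bF_p)$ acts on it, and $D$ has simple normal crossings.
\item The components of $D$ are indexed equivariantly by $(\bF_p^4\smallsetminus\{0\})/\pm1$. Each is isomorphic to the elliptic modular surface of level $p$, and two of them meet in a disjoint union of copies of $\bP^1$.
\item The dual complex $\Sigma$ of $D$ is a union of closed orientable triangulated surfaces, one for each zero-dimensional cusp, which meet only at vertices. Each surface is the quotient of the Farey tessellation by the principal congruence subgroup of level $p$ in $\operatorname{SL}_2(\bZ)$.
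\item $\overline Y$ is simply connected. Indeed, the loops around the components of $D$ are the $p$-th powers of the primitive transvections, and these generate $\Gamma(p)$ by \cite{Men65}.
\end{enumerate}

\begin{lemma}\label{lemma:boundary}
The group $\oH^2(D,\bZ)$ is torsion free.
\end{lemma}
\begin{proof}
Consider the spectral sequence $E_1^{a,b}=\oH^b(D^{(a)},\bZ)\Rightarrow\oH^{a+b}(D,\bZ)$, where $D^{(a)}$ is the disjoint union of the intersections of $a+1$ components. An elliptic surface with a section and nonconstant $j$-invariant has torsion free cohomology \cite[Section 1]{CZ79}, so $E_\infty^{0,2}$ is torsion free. We have $E_1^{1,1}=0$ by (2), and $E_2^{2,0}=\oH^2(\Sigma,\bZ)$ is free by (3). The differential $E_2^{0,1}\to E_2^{2,0}$ vanishes rationally for weight reasons, and therefore it vanishes. So all the graded pieces of $\oH^2(D,\bZ)$ are torsion free.
\end{proof}

\begin{lemma}\label{lemma:large}
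If $p\ge3$ and $s(p,0)>109$, there is an interior class in $\oH^2(\Gamma(p),\bZ)$ whose image in $\tH(\bF_p)$ is nonzero.
\end{lemma}
\begin{proof}
Write $B_p:=B(\bF_p)$, and let $\Lambda\subseteq\oH^2(\overline Y,\bZ)$ be the group of $B_p$-invariant classes which restrict to zero on $D$. Its elements come from $\oH^2_c(Y,\bZ)$, so their restrictions to $Y$ are interior. The space $\Lambda\otimes\bQ$ surjects onto $\oH^2_!(Y,\bQ)^{B_p}$, so $\Lambda$ has rank at least $s(p,0)$ by Proposition \ref{prop:SK}. The groups $\oH^2(\overline Y,\bZ)$ and $\oH^2(D,\bZ)$ are torsion free by (4) and Lemma \ref{lemma:boundary}, hence $\Lambda$ is saturated. Thus $\Lambda/p$ is a subspace of $\oH^2(\overline Y,\bF_p)^{B_p}$ of dimension at least $s(p,0)$.

The kernel of $\oH^2(\overline Y,\bF_p)\to\oH^2(Y,\bF_p)$ is $E/E'$, where $E=\oH^2_D(\overline Y,\bF_p)$ is the permutation module on the components of $D$, and $E'$ is the image of $\oH^1(Y,\bF_p)$. The group $B_p$ has four orbits on $\bF_p^4\smallsetminus\{0\}$, and it is generated by six elements: two for the torus and one for each positive root. Since $\dim E'\le10$ by Lemma \ref{lemma:congruence},
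$$\dim(E/E')^{B_p}\le\dim E^{B_p}+\dim\oH^1(B_p,E')\le4+6\cdot10.$$
Using Lemma \ref{lemma:congruence} again, the kernel of $\Lambda/p\to\tH(\bF_p)$ has dimension at most $64+45=109$.
\end{proof}

\begin{prop}\label{prop:input}
There is an absolute constant $c_0$ with the following property. For every $p$ there are integers $w,e\ge0$ with $w\le c_0$ and $p^e\le c_0$, and an interior class $\alpha\in\oH^2(\Gamma(p),V^{\otimes w})$, such that for every $k\ge1$ the image of $\alpha$ in $\tH(V^{\otimes w}/p^k)$ has order at least $p^{k-e}$.
\end{prop}
\begin{proof}
By \eqref{eq:newforms}, Lemma \ref{lemma:large} applies to all but finitely many primes. The class that it provides has order $p^k$ in $\tH(\bZ/p^k)$ by Lemma \ref{lemma:congruence}(3), so for these primes we take $w=e=0$.

For each of the remaining primes, choose an even $a$ with $s(p,a)>0$ and set $W=V^{\otimes2a}$. As $V_{a,a}$ is a summand of $W\otimes\bQ$, Proposition \ref{prop:SK} gives a class $\alpha\in\oH^2(\Gamma(p),W)$ of infinite order which comes from $\oH^2_c(\calA(p),W)$. The group $\oH^2(\Gamma(p),W)$ is finitely generated, and its quotient by $p^k$ injects into $\oH^2(\Gamma(p),W/p^k)$. So the reduction of $\alpha$ has order at least $p^{k-e'}$, with $e'$ independent of $k$. We conclude by Lemma \ref{lemma:congruence}(1).
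\end{proof}

\section{From level $p$ to level one}\label{sec:coefficients}
We now multiply $\alpha$ by a suitable section of a local system, and we transfer the product to $\calA$. The outcome is the following.

\begin{theorem}\label{thm:A2}
There is an absolute constant $c_1$ with the following property. For every prime power $P=p^s>2$ there are an even integer $N\le c_1P$, an integer $k$, and an interior class
$$x\in\oH^2(\calA,V^{\otimes N}/p^k)$$
such that the order of $\beta x\in\oH^3(\calA,V^{\otimes N})$ is divisible by $P$.
\end{theorem}

\subsection{Steinberg modules}\label{subsec:steinberg}
In this subsection and in the next one, all representations of $G$ are taken over $\bZ_{(p)}$. We refer to \cite[Part II]{Jan03} for background.

For a dominant weight $\lambda=(\lambda_1,\lambda_2)$ we set $|\lambda|:=\lambda_1+\lambda_2$. We denote by $\Delta(\lambda)$ the Weyl module, and by $\nabla(\lambda)$ the module of global sections of the corresponding line bundle on the flag variety. They are free of the same rank, their formation commutes with reduction modulo $p$, and $\nabla(d,0)=\Sym^dV$. The sum $R:=\bigoplus_\lambda\nabla(\lambda)$ is a commutative graded ring, and $R/p$ is a domain. We set $\rho:=(2,1)$ and
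$$S_j:=\nabla((j-1)\rho)\qquad(j\ge1).$$
This module has rank $j^4$. We call $j$ \emph{good} if $S_j/p$ is a simple representation of the algebraic group $G_{\bF_p}$.

\begin{lemma}\label{lemma:steinberg}
The following hold.
\begin{enumerate}
\item For all integers $t,k\ge1$ there is an integer $J$ with $t\le J\le3t^2$ such that $Jp^k$ is good.
\item If $j$ is good, then $S_j$ is a direct summand of $V^{\otimes3(j-1)}$.
\item If $\lambda$ and $\mu:=(j-1)\rho-\lambda$ are dominant, then there is a $G$-equivariant map $\nabla(\lambda)\to V^{\otimes|\mu|}\otimes S_j$ which is injective modulo $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The powers of $p$ are good, since they give the Steinberg modules \cite[II.3.18]{Jan03}. So if $p<3t$ we can take for $J$ the least power of $p$ which is at least $t$. If $p\ge3t$ we take $J=t$. Then $(J-1)\rho$ lies in the closure of the lowest alcove, so $J$ is good \cite[II.5.6]{Jan03}. By the tensor product theorem \cite[II.3.17]{Jan03}, the simple module of highest weight $(p^k-1)\rho+p^k(J-1)\rho$ has dimension $p^{4k}J^4$, so $Jp^k$ is good. This proves (1).

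For (2), consider
$$v=\big(e_1\otimes(e_1\otimes e_2-e_2\otimes e_1)\big)^{\otimes(j-1)}\quad\text{and}\quad
v^*=\big((e_1^*\otimes e_2^*-e_2^*\otimes e_1^*)\otimes e_1^*\big)^{\otimes(j-1)}.$$
The vector $v$ is an eigenvector for $B$ of weight $(j-1)\rho$, and the functional $v^*$ is an eigenvector for the opposite Borel subgroup, of the opposite weight. By the universal properties of $\Delta$ and $\nabla$, they define maps
$$\Delta((j-1)\rho)\to V^{\otimes3(j-1)}\to S_j.$$
As $v^*(v)=\pm1$, the composition is nonzero modulo $p$. It is then surjective since $j$ is good, and it is an isomorphism since the ranks agree.

For (3), the functional $(e_1^*)^{\otimes(\mu_1-\mu_2)}\otimes(e_1^*\otimes e_2^*-e_2^*\otimes e_1^*)^{\otimes\mu_2}$ defines in the same way a map $V^{\otimes|\mu|}\to\nabla(\mu)$ which is nonzero modulo $p$. Multiplication in $R$ gives
$$\nabla(\lambda)\to\operatorname{Hom}(\nabla(\mu),S_j)\to\operatorname{Hom}(V^{\otimes|\mu|},S_j)\cong V^{\otimes|\mu|}\otimes S_j.$$
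This map is injective modulo $p$ because $R/p$ is a domain.
\end{proof}

\subsection{Invariant vectors modulo $p^k$}
Let $A$ be an $\bF_p[G(\bF_p)]$-module and $T$ a representation of $G$. For $u\in A$ and $\phi\in T$ we set
$$\operatorname{Nm}(u\otimes\phi):=\sum_{\gamma\in G(\bF_p)}\gamma u\otimes\gamma\phi\ \in\ A\otimes T=A\otimes_{\bF_p}T/p.$$

\begin{prop}\label{prop:coefficients}
For every $w\ge0$ there is a constant $c(w)$, independent of $p$, with the following property. Let $k\ge1$, let $A$ be an $\bF_p[G(\bF_p)]$-module, and let $0\ne u\in A$. Then there are an integer $n\le c(w)p^k$, a direct summand $T$ of $V^{\otimes n}$ and a vector $\phi\in T$ such that:
\begin{enumerate}
\item the image of $\phi$ in $T/p^k$ is fixed by $\Gamma(p)$,
\item $\operatorname{Nm}(u\otimes\phi)\ne0$, and
\item every irreducible constituent of $V^{\otimes w}\otimes T\otimes\bQ$ is regular.
\end{enumerate}
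\end{prop}
\begin{proof}
Set $t:=1157+w$ and $q:=p^{k-1}$. By Lemma \ref{lemma:steinberg} we can choose $t\le J\le3t^2$ and $4\le J'\le48$ such that $Jp^k$ and $J'p^k$ are good. Fix $f\in\nabla((J-1)p\rho)$ which is nonzero modulo $p$.

\textbf{Step 1:} There are $d_1,\dots,d_4\le4(p-1)$ and $F\in\bigotimes_{i=1}^4\Sym^{d_i}V$ such that $\operatorname{Nm}(u\otimes f\otimes F)\ne0$.

We view $(\Sym V)^{\otimes4}$ as the ring of polynomial functions on $(V^\vee)^4$, in $16$ variables. Let $z\in(V^\vee/p)^4$ be a basis of $V^\vee/p$. Its stabilizer in $G(\bF_p)$ is trivial. The characteristic function of $z$ on $(V^\vee/p)^4$ is given by a polynomial $\delta$ of degree at most $p-1$ in each variable. Evaluating the last factor of $\operatorname{Nm}(u\otimes f\otimes\delta)$ at $z$ gives $u\otimes f\ne0$. So we can take for $F$ one of the monomials of $\delta$.

\textbf{Step 2:} Properties (1) and (2) hold for the vector
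$$\phi_0:=(f\otimes F)^q\ \in\ M:=\nabla((J-1)p^k\rho)\otimes\bigotimes_{i=1}^4\Sym^{qd_i}V,$$
where the power is taken in the commutative ring $R':=R\otimes(\Sym V)^{\otimes4}$.

If two elements of $R'$ are congruent modulo $p$, then their $q$-th powers are congruent modulo $p^k$. Since $\Gamma(p)$ acts trivially on $R'/p$, it fixes $\phi_0$ modulo $p^k$. The ring $R'/p$ is a domain, so raising to the $q$-th power is an injective $\bF_p$-linear endomorphism of it, which commutes with $G(\bF_p)$. After tensoring with $A$, it sends $\operatorname{Nm}(u\otimes f\otimes F)$ to $\operatorname{Nm}(u\otimes\phi_0)$. So the latter is nonzero.

\textbf{Step 3:} We embed $M$ in a summand of a tensor power of $V$.

Let $j'=J'p^k$. Since $qd_i\le j'-1$, the weight $(j'-1)\rho-(qd_i,0)$ is dominant. Points (3) and (2) of Lemma \ref{lemma:steinberg} give a map $\Sym^{qd_i}V\to V^{\otimes n_i}$ with $n_i\le6(j'-1)\le288p^k$. Point (3) also gives a map
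$$\nabla((J-1)p^k\rho)\to V^{\otimes3(p^k-1)}\otimes S_{Jp^k}.$$
All these maps are injective modulo $p$, hence so is their tensor product
$$M\to T:=V^{\otimes n'}\otimes S_{Jp^k},\qquad n'\le(4\cdot288+3)p^k=1155p^k.$$
The image $\phi$ of $\phi_0$ therefore satisfies (1) and (2). As $Jp^k$ is good, $T$ is a direct summand of $V^{\otimes n}$ with $n=n'+3(Jp^k-1)\le(1155+9t^2)p^k$.

\textbf{Step 4:} Property (3) holds.

The highest weight of a constituent of $V^{\otimes(w+n')}\otimes S_{Jp^k}\otimes\bQ$ has the form $(Jp^k-1)\rho+\eta$, for a weight $\eta$ of $V^{\otimes(w+n')}$. We have $|\eta_1|+|\eta_2|\le w+n'<Jp^k-1$ by our choice of $t$, so this highest weight is regular.
\end{proof}

\subsection{Torsion on $\calA$}
We will use that
\begin{equation}\label{eq:vanishing}
\oH^2(\Gamma,V_{a,b})=0\qquad\text{if }a>b>0.
\end{equation}
This is a case of the vanishing theorem of Li and Schwermer \cite{LS04}. It also follows from \cite[Theorem 2.1]{Pet15} and Poincar\'e duality.

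\begin{proof}[Proof of Theorem \ref{thm:A2}]
Let $w$, $e$ and $\alpha$ be as in Proposition \ref{prop:input}, and set $W=V^{\otimes w}$ and $k=s+e$. The image $\widetilde\alpha$ of $\alpha$ in $\tH(W/p^k)$ has order $p^r$ for some $r\ge s$. Let $A\subseteq\tH(W/p^k)$ be the submodule of the elements which are fixed by $\Gamma(p)$ and killed by $p$. We apply Proposition \ref{prop:coefficients} to the nonzero element $u:=p^{r-1}\widetilde\alpha$ of $A$, and we obtain $n$, $T$ and $\phi$. The integer $N:=w+n$ is at most $c_0+c(w)c_0P$. Since $w\le c_0$, this is bounded by $c_1P$ for an absolute constant $c_1$.

We regard $\phi$ as an element of $\oH^0(\Gamma(p),T/p^k)$, and we let
$$x\in\oH^2(\Gamma,W\otimes T/p^k)\subseteq\oH^2(\Gamma,V^{\otimes N}/p^k)$$
be the transfer of $\alpha\cup\phi$. It is interior by Observation \ref{obs:interior}. The restriction of $x$ to $\Gamma(p)$ is the sum of the translates of $\alpha\cup\phi$ by $G(\bF_p)$. So the image of $p^{r-1}x$ in
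$$\tH(W\otimes T/p^k)=\tH(W/p^k)\otimes T\supseteq A\otimes T$$
is $\operatorname{Nm}(u\otimes\phi)\ne0$. In other words, $p^{r-1}x$ does not vanish on any subgroup of finite index.

Assume that $p^{r-1}\beta x=0$. Since $W\otimes T$ is a direct summand of $V^{\otimes N}\otimes\bZ_{(p)}$, the class $p^{r-1}x$ is then the reduction of some $y\in\oH^2(\Gamma,W\otimes T)$. By \eqref{eq:vanishing} and Proposition \ref{prop:coefficients}(3) the class $y$ is torsion, so it is the Bockstein of an element of $\oH^1(\Gamma,W\otimes T/p^i)$ for some $i$. This element vanishes on a subgroup of finite index by Observation \ref{obs:limit}. Hence so do $y$ and $p^{r-1}x$, which is a contradiction. As $\beta x$ is killed by $p^k$, its order is divisible by $p^r$, and thus by $P$.

Finally, if $N$ were odd, the central element $-1\in\Gamma$ would act by $-1$ on $V^{\otimes N}$, and $\oH^*(\Gamma,V^{\otimes N})$ would be killed by $2$. This is impossible since $P>2$.
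\end{proof}

\section{Torsion in the cohomology of $\Mbar_{g,n}$}\label{sec:curves}
\subsection{Genus two}
We identify $\calM_2^{\ct}$ with $\calA$ through the Torelli map, and $V$ with the local system of the first cohomology groups of the fibers of $\calX\to\calA$.

\begin{prop}\label{prop:genus2}
For every prime power $P=p^s>1$ there is an even integer $N\le2c_1P$ with the following property. If a proper stack $\calY$ contains as an open substack either $\calX^n$ with $n\ge N$ or $\calM_{2,n}^{\ct}$ with $n\ge N+1$, then $\oH^{N+3}(\calY,\bZ)$ has an element of order $P$.
\end{prop}
\begin{proof}
We apply Theorem \ref{thm:A2} to $P$ if $p$ is odd, and to $2P$ if $p=2$. We obtain $N$ and an interior class $x\in\oH^2(\calA,V^{\otimes N}/p^k)$ such that the order of $2\beta x$ is divisible by $P$.

Since $\calX\to\calA$ has a section, the Leray spectral sequence shows that there is a class $\theta\in\oH^1(\calX,V^\vee)$ which restricts to the identity of $V$ on each fiber. Let $\kappa\in\oH^N(\calX^N,(V^\vee)^{\otimes N})$ be the product of its $N$ pull-backs. For a class $y$ on $\calA$ with coefficients in $V^{\otimes N}$ or $V^{\otimes N}/p^k$, we denote by $\sigma(y)$ the class on $\calX^N$ obtained by pulling back $y$, multiplying by $\kappa$, and contracting the coefficients. Then $\sigma(x)\in\oH^{N+2}(\calX^N,\bZ/p^k)$ is interior, and $\beta\sigma(x)=\sigma(\beta x)$ because $\kappa$ is integral.

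Let $\calU:=\calM_{2,N+1}^{\ct}$, with marked points $z_0,\dots,z_N$, and let $\pi:\calU\to\calA$ be the projection. It is a proper representable morphism of smooth stacks, of relative dimension $N+1$. The Abel--Jacobi sections $[z_i-z_0]$ extend over the curves of compact type, and they define a proper morphism $h:\calU\to\calX^N$ over $\calA$. Let $\psi\in\oH^2(\calU,\bZ)$ be the pull-back of the cotangent class along the map $\calU\to\calM_{2,1}^{\ct}$ which remembers only $z_0$. Consider the bilinear form
$$b:=\pi_*(h^*\kappa\cup h^*\kappa\cup\psi)\in\oH^0(\calA,(V^\vee)^{\otimes N}\otimes(V^\vee)^{\otimes N}).$$
We can compute it on the fiber over a smooth curve $X$. This fiber maps birationally onto $X^{N+1}$, and all the classes involved are pulled back from $X^{N+1}$. For $v_i,v_i'\in V=\oH^1(X,\bZ)$ we get
$$b(\otimes v_i,\otimes v_i')=\int_{X^{N+1}}\prod_{i=1}^N(\operatorname{pr}_i^*v_i-\operatorname{pr}_0^*v_i)\prod_{i=1}^N(\operatorname{pr}_i^*v'_i-\operatorname{pr}_0^*v'_i)\cdot\operatorname{pr}_0^*K_X=\pm2\prod_{i=1}^N\int_Xv_i\cup v_i',$$
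since $K_X$ is twice the class of a point. So $b$ is twice a unimodular form. We use this unimodular form to identify $(V^\vee)^{\otimes N}$ with $V^{\otimes N}$. Then the projection formula gives
$$\pi_*\big(h^*\sigma(\beta x)\cup h^*\kappa\cup\psi\big)=\pm2\beta x.$$
Therefore the Bockstein of the interior class $h^*\sigma(x)$ has order divisible by $P$, and the same is then true for $\sigma(x)$.

The projections $\calX^n\to\calX^N$ and $\calM_{2,n}^{\ct}\to\calU$ are proper and have sections. Pulling back along them, we obtain in both cases an interior class with coefficients in $\bZ/p^k$ on an open substack of $\calY$, whose Bockstein has order divisible by $P$. By Observation \ref{obs:interior} it extends to a class in $\oH^{N+2}(\calY,\bZ/p^k)$. The Bockstein of this extension is killed by $p^k$ and has order divisible by $P$, so one of its multiples has order $P$.
\end{proof}

Applying the proposition to every prime power $P\le m$ proves Theorem \ref{thm:compactifications}.

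\subsection{Gluing maps}
We now use boundary strata to increase the genus and the rank of the torsion.

\begin{lemma}\label{lemma:gluing}
Let $g\ge2$ and $n\ge2$. With integer coefficients:
\begin{enumerate}
\item $\oH^j(\Mbar_{g,n})$ is a direct summand of $\oH^j(\Mbar_{g,n+1})$,
\item $\oH^j(\Mbar_{g,n})^{\oplus n}$ is a direct summand of $\oH^{j+2}(\Mbar_{g,n+2})$, and
\item if $g\ge3$, then $\oH^j(\Mbar_{2,n})$ is a direct summand of $\oH^{j+4}(\Mbar_{g,n+4})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Point (1) holds because the forgetful map has a section.

For (2) and $1\le i\le n$, let $\xi_i:\Mbar_{g,n}\times\Mbar_{0,4}\to\Mbar_{g,n+2}$ be the divisor of the curves having a rational tail with markings $\{i,n+1,n+2\}$. These divisors are pairwise disjoint, as their sets of markings overlap and are not nested. Let $\operatorname{pr}$ be the projection to $\Mbar_{g,n}$. The normal bundle of $\xi_i$ has degree $-1$ on the fibers of $\operatorname{pr}$. So $\operatorname{pr}_*\xi_{i'}^*\xi_{i*}\operatorname{pr}^*$ is $-\operatorname{Id}$ if $i=i'$, and it is zero otherwise. Hence $\sum_i\xi_{i*}\operatorname{pr}^*$ is split injective.

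For (3), consider the map
$$\xi:\Mbar_{2,n}\times\Mbar_{0,6}\times\Mbar_{g-2,2}\to\Mbar_{g,n+4}$$
which attaches the first and the last curve to the points $1$ and $2$ of the middle one. Each of the two new nodes has marked points on both sides, so it is determined by the way in which it splits the genus and the markings. Thus $\xi$ is a closed embedding of codimension two. The Euler class of its normal bundle is $(\psi'+\psi_1)(\psi''+\psi_2)$, where $\psi'$ and $\psi''$ are the cotangent classes on the two outer factors. Let $Z\cong\Mbar_{0,4}\times\Mbar_{0,4}$ be the divisor of $\Mbar_{0,6}$ separating $\{1,3,4\}$ from $\{2,5,6\}$, so that $\int_Z\psi_1\psi_2=1$. Given $y\in\oH^j(\Mbar_{2,n})$, the restriction of $\xi_*(y\times1\times1)$ to $\Mbar_{2,n}\times Z\times\{\mathrm{pt}\}$ is $y\,(\psi'+\psi_1)\psi_2$. Its integral along $Z$ is $y$, which gives the splitting.
\end{proof}

\subsection{Coarse spaces and their resolutions}
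The next lemma shows that the stack structure affects the torsion only by a factor which is independent of $n$.

\begin{lemma}\label{lemma:coarse}
For every $g\ge2$ there is an integer $d\ge1$ with the following property. Let $M$ be $\overline M_{g,n}$, or a smooth projective variety with a birational morphism to $\overline M_{g,n}$. Then multiplication by $d^2$ on $\oH^j(\Mbar_{g,n},\bZ)$ factors through $\oH^j(M,\bZ)$.
\end{lemma}
\begin{proof}
By \cite[Theorem 2.1]{KV04}, the stack $\Mbar_g$ has a finite flat cover by a smooth projective variety. Let $d$ be its degree. The map $\Mbar_{g,n}\to\Mbar_g$ is flat and projective, so by base change we get a finite flat, generically \'etale cover $f:Z\to\Mbar_{g,n}$ of degree $d$, where $Z$ is a projective scheme. Let $\tau:\Mbar_{g,n}\to\overline M_{g,n}$ be the coarse space map.

The composition of $\bZ\to f_*\bZ$ with the trace $f_*\bZ\to\bZ$ is multiplication by $d$. Since $\tau f$ is a finite morphism of schemes, $R\tau_*f_*\bZ$ is concentrated in degree zero. Hence the trace $R\tau_*f_*\bZ\to R\tau_*\bZ$ factors through $\tau_*\bZ=\bZ$. We obtain a map $\operatorname{tr}:\oH^j(\Mbar_{g,n},\bZ)\to\oH^j(\overline M_{g,n},\bZ)$ with $\tau^*\circ\operatorname{tr}=d$. This settles the case of the coarse space.

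In the other case, choose a resolution $Z'\to Z$ such that $Z'\to\overline M_{g,n}$ factors through $M$. The composition $f':Z'\to\Mbar_{g,n}$ is proper and generically finite of degree $d$, so $f'_*f'^*\tau^*\operatorname{tr}=d^2$. We conclude since $f'^*\tau^*$ factors through $\oH^j(M,\bZ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $c_1$ is a positive integer, and we set $N:=2c_1m$. By Proposition \ref{prop:genus2}, for every prime power $P\le m$ there is an even $N_P\le N$ such that $\oH^{N_P+3}(\Mbar_{2,N_P+1},\bZ)$ has an element of order $P$. We apply Lemma \ref{lemma:gluing}(2) exactly $(N-N_P)/2+m$ times. In each of the last $m$ steps there are at least $m$ marked points, so
$$(\bZ/P)^{\oplus m^m}\subseteq\oH^{N+2m+3}(\Mbar_{2,N+2m+1},\bZ).$$
The right hand side does not depend on $P$, so it contains $(\bZ/L_m)^{\oplus m^m}$. Points (3) and (1) of Lemma \ref{lemma:gluing} carry this subgroup to $\Mbar_{g,n}$ for all $g\ge2$ and $n\ge N+2m+5$, in an odd degree $j\le N+2m+7$. This proves the statement for the stack, with $C=2c_1+6$.

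Let now $M$ and $d$ be as in Lemma \ref{lemma:coarse}, and assume that $n\ge Cd^2m$. Since $d^2L_m$ divides $L_{d^2m}$, the first part gives a subgroup $(\bZ/d^2L_m)^{\oplus m^m}\subseteq\oH^j(\Mbar_{g,n},\bZ)$ with $j\le Cd^2m$ odd. By Lemma \ref{lemma:coarse}, its image in $\oH^j(M,\bZ)$ is a finite group which surjects onto $(\bZ/L_m)^{\oplus m^m}$. A finite abelian group contains a copy of each of its quotients, and this concludes the proof.
\end{proof}

\begin{remark}
The stack $\Mbar_{g,n}$ is smooth and proper over $\bZ$. By smooth and proper base change, the $p$-primary part of the torsion in Theorem \ref{thm:main} is present in the \'etale cohomology of $\Mbar_{g,n}$ with coefficients in $\bZ_p$ over every algebraically closed field of characteristic different from $p$.
\end{remark}

\begin{remark}
On a resolution of $\overline M_{g,n}$, Poincar\'e duality produces the same torsion groups in even degree. Each nonzero element of these groups is either a counterexample to the integral Hodge conjecture, or the class of a cycle which is numerically trivial and not algebraically trivial. Our argument does not determine which of them are algebraic. It also gives no information in genus one, since a modular curve has no interior classes outside the middle degree.
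\end{remark}

\end{document}
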